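\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\def\E{\mathbb E}\def\hE{\widehat{\mathbb E}}\def\R{\mathbb R}
\def\cP{\mathcal P}\def\cB{\mathcal B}\def\cU{\mathcal U}\def\cF{\mathcal F}
\def\cN{\mathcal N}\def\cG{\mathcal G}\def\cM{\mathcal M}
\def\N{{\sf N}}\def\Var{{\rm Var}}\def\se{\widehat{\rm se}}
\def\<{\langle}\def\>{\rangle}\def\tO{\widetilde O}
\def\db{\widehat\beta^{\rm d}}\def\brho{\bar\rho}\def\beps{\bar\epsilon}

\title{Debiasing the Lasso Beyond the Square-Root Barrier:\\
Optimal Variance With and Without Computational Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

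\begin{abstract}
For Gaussian designs with unknown covariance, root-$n$ inference on one regression coefficient fails once the coefficient vector and the relevant row of the precision matrix both have more than about $\sqrt n$ nonzero entries. We study sub-Gaussian designs in which the covariate of interest is a sparse linear function of the others plus an independent innovation of unknown law $f$. For sparsity $s=n^a$, we find the optimal asymptotic variance at every $a<1$ outside a sequence of transition points.

There are two answers. Let $k=\lfloor 1/(1-a)\rfloor$, and let $I_K$ be the squared distance in $L^2(f)$ from the innovation to the span of $f'/f,\dots,f^{(K-1)}/f$. A debiased Lasso with a nonlinear score attains variance $\sigma^2/I_k$ in polynomial time. Under the partite planted clique conjecture, no polynomial-time procedure does better. Without computational constraints, the optimum is $\sigma^2/I_{k-1}$ as soon as $a>2/3$. Both variances are finite for every non-Gaussian $f$, and their ratio can be arbitrarily large. The improvement comes from an entropy bound for cumulants of the design along sparse directions, which allows the Lasso to be corrected simultaneously in all the directions that produce the leading bias.
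\end{abstract}

\section{Introduction}

\subsection{Background}

We observe $n$ independent copies of $(y,x)$, where $x=(d,z)\in\R\times\R^{p-1}$ and
\begin{equation}\label{eq:model}
y=\beta d+\<\vartheta,z\>+w,\qquad d=\<\gamma,z\>+v .
\end{equation}
The noise $w\sim\N(0,\sigma^2)$ is independent of $x$. The goal is inference on the first coordinate $\beta$ of $\theta=(\beta,\vartheta)$ when $p\gg n$. The second equation is the regression of $d$ on the other covariates, so $(1,-\gamma)$ is proportional to the first row of $\Omega=\Sigma^{-1}$, where $\Sigma=\E xx^{\sf T}$ is unknown.

The debiased Lasso \cite{ZZ,vdG,JM14} corrects the Lasso estimate of $\beta$ by correlating its residuals with an estimate of $v$. For Gaussian designs, Javanmard and Montanari \cite{JM} proved that it has a Gaussian limit at nearly optimal sample size, provided that $\vartheta$ or the rows of $\Omega$ have $o(\sqrt n/\log p)$ nonzero entries. Building on \cite{CG}, they also showed that such a condition is necessary. They left non-Gaussian designs open.

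A key fact in their proof is that, for a Gaussian design, \emph{$v$ is independent of $z$}. We keep this property, let the law $f$ of $v$ be arbitrary, and call $v$ the \emph{innovation}. It is known that a non-Gaussian innovation admits estimating equations that are less sensitive to errors in $\vartheta$ and $\gamma$, so that the root-$n$ rate can survive beyond sparsity $\sqrt n$ \cite{MSZ,JMS}. These equations have a larger variance, and it was not known how much of the loss is necessary.

\begin{quote}
\emph{How precise can valid inference on $\beta$ be at each level of sparsity, and can this precision be reached by an efficient algorithm?}
\end{quote}

\subsection{Main results}

Throughout, $\vartheta$ and $\gamma$ have at most $s$ nonzero entries, and
\[
s=\lceil n^a\rceil,\qquad p=\lceil n^b\rceil,\qquad 0<a<1,\qquad b>\max(1,2a).
\]
We assume that $1/(1-a)$ is not an integer, and set
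\[
k=\Big\lfloor\frac1{1-a}\Big\rfloor,\qquad
k_*=\begin{cases}k&\text{if }k\le2,\\ k-1&\text{if }k\ge3.\end{cases}
\]
Say that $f$ \emph{has a Gaussian component} if $v=v_0+\nu G$, with $\nu>0$ and $G\sim\N(0,1)$ independent of $v_0$. For such $f$, define
\begin{equation}\label{eq:IK}
I_K(f)=\min_{c_1,\dots,c_{K-1}}\E\Big(v-\sum_{j=1}^{K-1}c_j(-1)^j\frac{f^{(j)}(v)}{f(v)}\Big)^2 .
\end{equation}
Thus $I_1=\Var(v)$ and $I_2=\Var(v)-1/J(f)$, where $J(f)$ is the Fisher information for location.

The model class $\cP_n(L)$ is given in Definition \ref{def:class}. It consists of well-conditioned sub-Gaussian designs whose quadratic forms concentrate, and $L$ bounds the constants involved. A sequence of tests of $\beta=0$ is \emph{valid} at level $\alpha$ if, for every $L$, its largest rejection probability over the members of $\cP_n(L)$ with $\beta=0$ is at most $\alpha+o(1)$. Fix $f$, $\sigma$, $t>0$ and a large enough $L$. The \emph{minimax power} is the lower limit of the smallest rejection probability over the members of $\cP_n(L)$ with innovation law $f$, noise level $\sigma$ and $\beta=t/\sqrt n$. Let $q_\alpha=\Phi^{-1}(1-\alpha)$.

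\begin{thm}[Two efficiency bounds]\label{thm:intro}
Let $f$ be a centered, sub-Gaussian, non-Gaussian law with a Gaussian component.
\begin{enumerate}
\item[(a)] The largest minimax power of a valid test is $\Phi\big(t\sqrt{I_{k_*}(f)}/\sigma-q_\alpha\big)$.
\item[(b)] Assume Conjecture \ref{conj:pc} (partite planted clique), and that $v_0$ can be sampled in polynomial time. The largest minimax power of a valid polynomial-time test is $\Phi\big(t\sqrt{I_{k}(f)}/\sigma-q_\alpha\big)$.
\end{enumerate}
The optima are attained by debiased estimators with Gaussian limits of variance $\sigma^2/I_{k_*}(f)$ and $\sigma^2/I_k(f)$, respectively. These estimators do not use $f$, $\sigma$ or $L$.
\end{thm}

The optimal variance is $\sigma^2$ divided by the entry in the following table.
\begin{center}
\begin{tabular}{l|ccccc}
sparsity exponent $a$&$(0,\frac12)$&$(\frac12,\frac23)$&$(\frac23,\frac34)$&$(\frac34,\frac45)$&$(\frac45,\frac56)$\\[2pt]\hline
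polynomial time&$I_1$&$I_2$&$I_3$&$I_4$&$I_5$\\
unrestricted&$I_1$&$I_2$&$I_2$&$I_3$&$I_4$
\end{tabular}
\end{center}

\begin{remark}
For Gaussian $f$ we have $I_2=0$, so the square-root barrier is the case in which the first step of this staircase is infinite. For every other sub-Gaussian $f$, the whole staircase is bounded. For each $k\ge3$, the ratio $I_{k-1}/I_k$ is unbounded over two-component Gaussian mixtures (Proposition \ref{pro:I}).
\end{remark}

\begin{remark}
The Lasso error has size about $\rho=\sqrt{s/n}$, and $k$ is the smallest order of orthogonality for which the bias $\rho^{k+1}$ is below $n^{-1/2}$. Part (b) says that efficient algorithms gain nothing from sparsity beyond this error bound. Part (a) says that, for $a>2/3$, exhaustive search gains exactly one more order.
\end{remark}

\subsection{Extensions and applications}

\noindent{\bf Confidence intervals.} Both estimators yield intervals with uniform asymptotic coverage over $\cP_n(L)$, including at Gaussian innovations, where the intervals may be uninformative. Conversely, a studentized estimator with a uniform Gaussian limit defines a valid test. Theorem \ref{thm:intro} therefore bounds its asymptotic variance from below.

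\medskip\noindent{\bf General innovations.} The Gaussian component is needed only in the lower bounds. The Gaussian limits hold for every sub-Gaussian innovation, discrete ones included.

\medskip\noindent{\bf Limitations.} Independence of $v$ and $z$ is a real restriction on non-Gaussian designs. The lower bound in part (b) rests on a conjecture, while all our other results are unconditional. We do not treat the transition points $a=1-1/j$ or the range $s=n^{1-o(1)}$.

\subsection{Organization and contributions}

Section \ref{sec:related} reviews earlier work. The contributions are as follows.
\begin{enumerate}
\item Section \ref{sec:results} defines the two estimators and states their Gaussian limits. The main new ingredient is a search step that removes the leading cumulant from the bias.
\item Section \ref{sec:lower} states matching statistical and computational lower bounds. Both hold at a single alternative, in which $z$ is standard Gaussian and affects neither $d$ nor $y$.
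\end{enumerate}
The proofs are in Sections \ref{sec:upperproof}--\ref{sec:pcproof} and Appendix \ref{app:I}.

\section{Related work}\label{sec:related}

The square-root barrier was established in \cite{RSZZ,CG,JM}. Bellec and Zhang \cite{BZ} sharpened the Gaussian-design theory of \cite{JM}, and Lu \cite{Lu} obtained minimax rates in the proportional regime. The barrier results use a Gaussian innovation.

The closest work concerns higher-order orthogonality. Mackey, Syrgkanis and Zadik \cite{MSZ} showed that second-order orthogonal moments exist in the partially linear model exactly when the innovation is non-Gaussian. They reached sparsity $o(n^{2/3}/\log p)$. Jin, Mackey and Syrgkanis \cite{JMS} used cumulants to reach any fixed order, and proved lower bounds on rates for Gaussian and binary treatments. The possibility of root-$n$ inference beyond sparsity $\sqrt n$ is due to these papers.

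Projecting a score off higher derivatives of the likelihood goes back to Bhattacharyya's bounds and to Waterman and Lindsay \cite{WL}. It was recently developed in \cite{BJW}; see also \cite{ET} on the cost of second-order orthogonality. Our polynomial-time estimator is an adaptive version of this projection. To our knowledge, these works contain neither the lower bounds for sparse models given here nor the fact that exact sparsity makes the projection of order $k$ suboptimal.

Planted clique reductions for sparse problems start with \cite{BR}. Our reduction uses the Gaussianization of \cite{MW,BBH} and a variant of the block rotations of Brennan and Bresler \cite{BB}. Computational barriers have recently been studied for testing general linear functionals \cite{XH} and for detecting cumulant tensors \cite{THZ}. The gap found here concerns the variance of a single coefficient that is estimable at rate $n^{-1/2}$. Our entropy bound uses Maurey's sampling method, and is a bound on gradient complexity in the sense of \cite{CD,El}.

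\section{Main results: Gaussian limit theorems}\label{sec:results}

\subsection{General notations}

We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\kappa(X_1,\dots,X_j)$ for a joint cumulant. Constants $c,C$ may depend on $a,b,L$, and also on $f,\sigma,t$ when these are fixed. Statements that hold with high probability (w.h.p.), or in probability, are uniform over the class under consideration. The notation $\tO(r_n)$ means at most $r_n(\log n)^C$, and $\tO_P(r_n)$ means that this bound holds w.h.p. Set
\[
\rho=\sqrt{s/n},\qquad \brho=\rho\log^3n,\qquad \epsilon=s^{-1/(2k)},\qquad \beps=\epsilon\log n .
\]
The inequalities $1-1/k<a<k/(k+1)$ give
\begin{equation}\label{eq:rates}
\sqrt n\,\rho^k\ge n^{c},\qquad \sqrt n\,\rho^{k+1}\le n^{-c},\qquad \rho\le n^{-c}\epsilon,\qquad
\sqrt n\,\rho^k\epsilon\le n^{-c}\ \ (k\ge2).
\end{equation}
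For the last one, the exponent of $n$ on the left is $\frac{k-1}{2k}\{a(k+1)-k\}<0$.

\subsection{Preliminaries}

\begin{definition}\label{def:class}
$\cP_n(L)$ is the set of laws of the form \eqref{eq:model} such that:
\begin{enumerate}
\item[$(i)$] $\E e^{\<u,x\>}\le e^{L\|u\|^2/2}$ for all $u$, $\Sigma\succeq {\rm I}/L$, and $1/L\le\sigma\le L$;
\item[$(ii)$] $\Var(z^{\sf T}Az)\le L\|A\|_F^2$ for all matrices $A$;
\item[$(iii)$] $v$ is independent of $z$, and $\|\vartheta\|_0,\|\gamma\|_0\le s$.
\end{enumerate}
\end{definition}

Condition $(ii)$ holds for bounded linear images of vectors with independent sub-Gaussian entries, and for laws satisfying a Poincar\'e inequality. It is used only for the search step. By $(i)$, $x$ is centered and $\|(1,-\gamma)\|^2\le L\Var(v)\le L^2$. Hence $v$ is uniformly sub-Gaussian.

To extend \eqref{eq:IK} to general $f$, let $\cF_\infty$ be the space of real trigonometric polynomials with dyadic rational frequencies. It is dense in $L^2(f)$ by uniqueness of Fourier transforms. Define
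\[
\cN_K=\{\psi\in\cF_\infty:\ \E\psi^{(j)}(v)=0,\ 0\le j<K\},\qquad
I_K(f)=\sup_{\psi\in\cN_K}\E\{2v\psi(v)-\psi(v)^2\}.
\]
This is the squared norm of the projection of $v$ on the closure of $\cN_K$ in $L^2(f)$.

\begin{propo}\label{pro:I}
Let $f$ be centered and sub-Gaussian.
\begin{enumerate}
\item[(a)] If $f$ has a Gaussian component, the two definitions of $I_K(f)$ agree.
\item[(b)] If $f$ is not Gaussian, then $\inf_KI_K(f)>0$.
\item[(c)] For each $K\ge3$, $I_{K-1}(f)/I_K(f)$ is unbounded over two-component Gaussian mixtures.
\end{enumerate}
\end{propo}

Split the data into a \emph{pilot sample} of size $n_0=\lceil n/\log n\rceil$ and a \emph{main sample} of size $n_1=n-n_0$. Denote their empirical averages by $\hE_0$ and $\hE$. On the pilot sample, run the Lasso of $y$ on $x$ and of $d$ on $z$, with $\lambda=(\log n)^2/\sqrt n$. In each fit, keep only the $s$ largest coefficients of $z$. Call the results $\widehat\theta$ and $\widehat\gamma$.

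\begin{lemma}\label{lem:lasso}
W.h.p., $\|\widehat\theta-\theta\|\le\brho$ and $\|\widehat\gamma-\gamma\|\le\brho$.
\end{lemma}
\begin{proof}
Since $n_0\gg s\log p$, condition $(i)$ implies that both designs have restricted eigenvalues bounded below w.h.p.\ \cite{RZ}. By Bernstein's inequality, $\|\hE_0xw\|_\infty$ and $\|\hE_0zv\|_\infty$ are at most $C\sqrt{(\log p)/n_0}\le\lambda/2$ w.h.p. On these events the Lasso error is at most $C\sqrt s\,\lambda$ \cite{BRT}. Keeping the $s$ largest entries at most doubles it.
\end{proof}

\subsection{Statement of main theorems}

\paragraph{The debiasing step.}
The inputs are an order $K\ge1$ and an estimate $\theta^0=(\beta^0,\vartheta^0)$ computed from the pilot sample. Let $M$ be the largest power of two not exceeding $\log n$, and let
\[
\cF=\Big\{\psi(u)=\sum_{l=0}^{M^2}\big(c_l\cos(lu/M)+c_l'\sin(lu/M)\big):\ \sum_l(|c_l|+|c'_l|)\le M\Big\}.
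\]
On the main sample, form $T=d-\<\widehat\gamma,z\>$, and let $\widehat\psi$ solve the quadratic program
\begin{equation}\label{eq:qp}
\text{maximize}\ \ \hE\{2T\psi(T)-\psi(T)^2\}\quad\text{over }\psi\in\cF,\quad
\text{subject to}\ \ \hE\psi^{(j)}(T)=0,\ \ 0\le j<K .
\end{equation}
The procedure \emph{abstains} if $\hE\widehat\psi(T)^2<1/M$ or $\hE[d\,\widehat\psi(T)]\le0$. Otherwise, with $\widehat\sigma^2=\hE(y-\<\theta^0,x\>)^2$, it returns
\begin{equation}\label{eq:db}
\db=\beta^0+\frac{\hE[\widehat\psi(T)(y-\<\theta^0,x\>)]}{\hE[d\,\widehat\psi(T)]},\qquad
\se=\frac{\widehat\sigma\,(\hE\widehat\psi(T)^2)^{1/2}}{\sqrt{n_1}\;\hE[d\,\widehat\psi(T)]}.
\end{equation}
The linear score $\psi(T)=T$ would give the estimator of \cite{ZZ}.

\paragraph{The search step.}
Let $k\ge3$, and let $\cB$ be the set of $2s$-sparse vectors in the unit ball of $\R^{p-1}$. Write
\[
\kappa[h,u]=\kappa\big(\<h,z\>,\underbrace{\<u,z\>,\dots,\<u,z\>}_{k-1}\big).
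\]
Let $\widehat\kappa[h,u]$ be the same cumulant under the empirical law of the pilot sample, after clipping $\<h,z\>$ and $\<u,z\>$ to $[-\log n,\log n]$. Using only the pilot sample, proceed as follows.
\begin{enumerate}
\item Choose a maximal subset $\cU\subset\cB$ such that $\sup_{h\in\cB}|\widehat\kappa[h,u]-\widehat\kappa[h,u']|>\beps$ for all distinct $u,u'\in\cU$.
\item For each $u\in\cU$, choose weights $\omega^u\in\R^{n_0}$ such that
\[
\hE_0(\omega^u)^2\le\log n,\qquad |\hE_0[\omega^ud]|\le\beps,\qquad
\sup_{h\in\cB}\big|\hE_0[\omega^u\<h,z\>]-\widehat\kappa[h,u]\big|\le\beps .
\]
\item Choose $\widetilde\theta=(\widetilde\beta,\widetilde\vartheta)$ such that
\[
\|\widetilde\vartheta\|_0\le s,\qquad \|\widetilde\theta-\widehat\theta\|\le\brho,\qquad
\max_{u\in\cU}\big|\hE_0[\omega^u(y-\<\widetilde\theta,x\>)]\big|\le\brho\,\epsilon .
\]
\end{enumerate}
The choices in steps 1 and 2 are measurable functions of the covariates alone. If a step is infeasible, or if $k\le2$, set $\widetilde\theta=\widehat\theta$.

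\begin{thm}[Gaussian limit]\label{thm:limit}
Let $(K,\theta^0)$ be either $(k,\widehat\theta)$, which gives a polynomial-time procedure, or $(k_*,\widetilde\theta)$. There is a standard Gaussian variable $Z$ such that, unless the procedure abstains,
\[
\frac{\db-\beta}{\se}=\frac{\sigma}{\widehat\sigma}(Z+R).
\]
Uniformly over $\cP_n(L)$, $|R|\le n^{-c}$ w.h.p.\ and $\widehat\sigma/\sigma\to1$ in probability.

Over the members of $\cP_n(L)$ with a given innovation law $f$ satisfying $I_K(f)>0$, the probability of abstaining tends to zero and $n\,\se^2/\sigma^2\to1/I_K(f)$ in probability.
\end{thm}

Consequently, the test that rejects when it does not abstain and $\db/\se>q_\alpha$ is valid. Its minimax power is $\Phi(t\sqrt{I_K(f)}/\sigma-q_\alpha)$. The interval $\db\pm q_{\alpha/2}\se$, replaced by $\R$ upon abstention, has asymptotic coverage at least $1-\alpha$ uniformly over $\cP_n(L)$.

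\section{Minimax lower bounds}\label{sec:lower}

In this section $f$ is centered, sub-Gaussian and has a Gaussian component. Let $P_*$ be the model with $z\sim\N(0,{\rm I})$, $\vartheta=\gamma=0$, $\beta=t/\sqrt n$, innovation law $f$ and noise level $\sigma$.

\begin{thm}[Statistical lower bound]\label{thm:stat}
The power of a valid test at $P_*$ is at most $\Phi(t\sqrt{I_{k_*}(f)}/\sigma-q_\alpha)+o(1)$.
\end{thm}

The computational bound uses the following conjecture of Brennan and Bresler \cite{BB}. As usual for such reductions, algorithms may use real arithmetic and Gaussian samples.

\begin{conj}[Partite planted clique]\label{conj:pc}
Fix $\varsigma>0$ and let $q\to\infty$. Divide $qN$ vertices into $q$ known parts of size $N=\lceil q^{1+\varsigma}\rceil$. Under the null, all edges are present independently with probability $1/2$. Under the alternative, a clique is added on one uniformly chosen vertex from each part. For every sequence of randomized polynomial-time tests, the rejection probabilities under the two hypotheses differ by $o(1)$.
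\end{conj}

\begin{thm}[Computational lower bound]\label{thm:comp}
Assume Conjecture \ref{conj:pc}, and that $v_0$ can be sampled in polynomial time. The power of a valid polynomial-time test at $P_*$ is at most $\Phi(t\sqrt{I_k(f)}/\sigma-q_\alpha)+o(1)$.
\end{thm}

Theorem \ref{thm:intro} follows from Proposition \ref{pro:I} and Theorems \ref{thm:limit}, \ref{thm:stat} and \ref{thm:comp}.

\section{Proof of Theorem \ref{thm:limit} (Gaussian limit)}\label{sec:upperproof}

\subsection{Outline of the proof}

Put $H=\<\vartheta-\vartheta^0,z\>$ and $U=\<\gamma-\widehat\gamma,z\>$, so that $T=v+U$. Since $y-\<\theta^0,x\>=(\beta-\beta^0)d+H+w$, the decomposition in the theorem holds with
\[
Z=\frac{\sqrt{n_1}\,\hE[w\widehat\psi(T)]}{\sigma(\hE\widehat\psi(T)^2)^{1/2}},\qquad
R=\frac{\sqrt{n_1}\,\hE[H\widehat\psi(T)]}{\sigma(\hE\widehat\psi(T)^2)^{1/2}} .
\]
Upon abstention, take for $Z$ an independent standard Gaussian and set $R=0$. The score $\widehat\psi(T)$ does not involve the noise in the main sample. Hence $Z$ is exactly standard Gaussian.

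We expand $R$ in the joint cumulants of $H$ and $U$. The constraints in \eqref{eq:qp} remove those of total order at most $K$. For $K=k$ this suffices. For $K=k-1$, the cumulant of order $k$ is still too large, and the search step is designed to reduce it.

\begin{lemma}[Cumulant bound]\label{lem:search}
Let $k\ge3$. W.h.p., $\|\widetilde\theta-\theta\|\le2\brho$ and
\[
\big|\kappa[\vartheta-\widetilde\vartheta,\gamma-\widehat\gamma]\big|\le10\,\brho^{\,k}\beps .
\]
\end{lemma}

\subsection{Technical steps}

Condition on a pilot sample for which the conclusions of Lemmas \ref{lem:lasso} and \ref{lem:search} hold. Then $H$ and $U$ are centered, independent of $v$, and sub-Gaussian with scale $C\brho$. The consistency of $\widehat\sigma$ follows.

Every $\psi\in\cF$ is a combination of the same $2(M^2+1)$ sinusoids, and the coefficients of $\psi^{(j)}$ have $\ell_1$ norm at most $M^{j+1}$. Chebyshev's inequality and a union bound therefore give, for each fixed $j$,
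\begin{equation}\label{eq:unif}
\sup_{\psi\in\cF}|(\hE-\E)\psi^{(j)}(T)|=\tO_P(n^{-1/2}),\qquad
\sup_{\psi\in\cF}|(\hE-\E)H\psi(T)|=\tO_P(\rho\,n^{-1/2}).
\end{equation}

\medskip\noindent$\bullet$ \emph{Bounding $R$.}
For complex $\zeta$ with $|\zeta|\le c/\brho$, we have $|\E e^{\zeta U}-1|\le1/2$ and $|\E He^{\zeta U}|\le C\brho$. On this disc,
\[
\Lambda(\zeta)=\frac{\E He^{\zeta U}}{\E e^{\zeta U}}=\sum_{j\ge1}\lambda_j\zeta^j,\qquad
\lambda_j=\frac1{j!}\kappa(H,\underbrace{U,\dots,U}_{j}),
\]
and Cauchy's estimate gives $|\lambda_j|\le(C\brho)^{j+1}$. Independence of $v$ implies $\E He^{\zeta T}=\Lambda(\zeta)\E e^{\zeta T}$. Apply this with $\zeta=\pm il/M$, which lies in the disc for large $n$. By linearity,
\[
\E[H\psi(T)]=\sum_{j\ge1}\lambda_j\,\E\psi^{(j)}(T)\qquad\text{for all }\psi\in\cF .
\]
For $\psi=\widehat\psi$ and $j<K$, the constraints and \eqref{eq:unif} give $\E\psi^{(j)}(T)=\tO_P(n^{-1/2})$. For $j\ge K$, use $|\psi^{(j)}|\le M^{j+1}$. Since $\hE\widehat\psi(T)^2\ge1/M$, we obtain
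\[
R=\tO_P\big(\rho+\sqrt n\,|\lambda_K|+\sqrt n\,\rho^{K+2}\big).
\]
If $K=k$, then $|\lambda_K|=\tO(\rho^{k+1})$. If $K=k-1$, then $|\lambda_K|=\tO(\rho^k\epsilon)$ by Lemma \ref{lem:search}. In both cases \eqref{eq:rates} shows that $|R|\le n^{-c}$ w.h.p.

\medskip\noindent$\bullet$ \emph{The limit of the standard error.}
Fix $f$. Use the same union bound together with $|\psi^{(j)}(T)-\psi^{(j)}(v)|\le M^{j+2}|U|$. Uniformly over $\psi\in\cF$ and up to errors $\tO_P(\rho)$,
\begin{equation}\label{eq:pop}
\hE\psi^{(j)}(T)\approx\E\psi^{(j)}(v),\qquad \hE\psi(T)^2\approx\E\psi(v)^2,\qquad
\hE[T\psi(T)]\approx\hE[d\,\psi(T)]\approx\E[v\psi(v)] .
\end{equation}
The functionals $\psi\mapsto\E\psi^{(j)}(v)$, $0\le j<K$, are linearly independent on $\cF_\infty$, because the characteristic function of $v$ does not vanish near zero. Choose $\Psi_0,\dots,\Psi_{K-1}\in\cF_\infty$ with $\E\Psi_i^{(j)}(v)=\mathbf 1\{i=j\}$.

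Subtracting an $o_P(1)$ combination of the $\Psi_i$ from $\widehat\psi$ produces an element of $\cN_K$. Conversely, any fixed element of $\cN_K$ becomes feasible for \eqref{eq:qp} w.h.p.\ after subtracting such a combination. By \eqref{eq:pop}, $\widehat\psi$ is thus within $o_P(1)$ of $\cN_K$ in $L^2(f)$, and its distance to $v$ is at most that of $\cN_K$ plus $o_P(1)$. By Pythagoras' theorem, $\widehat\psi$ converges in $L^2(f)$ to the projection of $v$ on the closure of $\cN_K$. Hence $\hE\widehat\psi(T)^2$ and $\hE[d\,\widehat\psi(T)]$ both converge to $I_K(f)$, which proves the last claim. \qed

\subsection{Proof of Lemma \ref{lem:search} (cumulant bound)}

Define the multilinear map $\Gamma$ with values in $\R^{p-1}$ by
\[
\<h,\Gamma(u_1,\dots,u_{k-1})\>=\kappa\big(\<h,z\>,\<u_1,z\>,\dots,\<u_{k-1},z\>\big),
\]
and write $\Gamma(u)=\Gamma(u,\dots,u)$. Then $\kappa[h,u]=\<h,\Gamma(u)\>$. By condition $(i)$, $\|\Gamma(u_1,\dots,u_{k-1})\|\le C\prod_i\|u_i\|$.

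Only the component of $\vartheta-\widetilde\vartheta$ along $\Gamma(\gamma-\widehat\gamma)$ matters. This direction is unknown. We show that it lies close to a set whose entropy is much smaller than $s$, so that all the candidates can be corrected together.

\begin{lemma}\label{lem:frob}
The linear map $\Gamma(\,\cdot\,,u_1,\dots,u_{k-2})$ has Frobenius norm at most $C\prod_i\|u_i\|$.
\end{lemma}
\begin{proof}
Let $X_i=\<u_i,z\>$, and let $X_S=(X_i)_{i\in S}$ for $S\subseteq\{1,\dots,k-2\}$. The formula for cumulants of products gives
\[
\kappa(z_j,z_l,X_1,\dots,X_{k-2})=\kappa(z_jz_l,X_1,\dots,X_{k-2})-\sum_{S}\kappa(z_j,X_S)\,\kappa(z_l,X_{S^c}).
\]
As a matrix in $(j,l)$, each term of the sum has rank at most one and norm at most $C\prod_i\|u_i\|$. Pairing the first term with a matrix $A$ gives $\kappa(z^{\sf T}Az,X_1,\dots,X_{k-2})$. Since $k\ge3$, this is unchanged when $z^{\sf T}Az$ is centered. Expand it in moments and apply Cauchy--Schwarz. The result is at most $C\Var(z^{\sf T}Az)^{1/2}\prod_i\|u_i\|$, and condition $(ii)$ completes the proof.
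\end{proof}

\begin{lemma}[Entropy bound]\label{lem:entropy}
Let $m=s\epsilon^2=s^{1-1/k}$. The set $\{\Gamma(u):u\in\cB\}$ can be covered by $\exp(Cm\log n)$ Euclidean balls of radius $C\epsilon$.
\end{lemma}
\begin{proof}
Fix $u\in\cB$. Form a random vector $\widehat u$ with independent coordinates as follows. For $u_l\ne0$, let $\widehat u_l=u_l/\pi_l$ with probability $\pi_l=\min(1,mu_l^2)$, and $\widehat u_l=0$ otherwise. For $u_l=0$, let $\widehat u_l=0$. Then
\[
\E\widehat u=u,\qquad {\rm Cov}(\widehat u)\preceq{\rm I}/m,\qquad \E\|\widehat u\|^2\le1+2s/m,\qquad \E\|\widehat u\|_0\le m .
\]
For independent copies $\widehat u^1,\dots,\widehat u^{k-1}$, write
\[
\Gamma(\widehat u^1,\dots,\widehat u^{k-1})-\Gamma(u)=\sum_{j=1}^{k-1}\Gamma(\widehat u^1,\dots,\widehat u^{j-1},\widehat u^j-u,u,\dots,u).
\]
In the $j$-th term, integrate first over $\widehat u^j$. Lemma \ref{lem:frob} and the symmetry of $\Gamma$ bound its expected squared norm by
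\[
\frac Cm\Big(\frac sm\Big)^{k-2}=Cs^{-1/k}=C\epsilon^2 .
\]
By Markov's inequality, there is a realization in which the difference has norm at most $C\epsilon$, while each $\widehat u^j$ has at most $Cm$ nonzero entries and norm at most $C\sqrt n$. Round these entries to a grid of mesh $n^{-C}$. This changes $\Gamma(\widehat u^1,\dots,\widehat u^{k-1})$ by at most $\epsilon$. Since $p$ is polynomial in $n$, there are at most $\exp(Cm\log n)$ rounded tuples.
\end{proof}

We now check the three steps of the search. Put $\ell_u(x)=\<\Omega(0,\Gamma(u)),x\>$. This variable is uniformly sub-Gaussian, and satisfies $\E[\ell_ud]=0$ and $\E[\ell_u\<h,z\>]=\kappa[h,u]$. Uniformly over $h,u\in\cB$, the quantities
\begin{equation}\label{eq:conc}
\widehat\kappa[h,u]-\kappa[h,u],\qquad (\hE_0-\E)[\ell_u\<h,z\>],\qquad \hE_0[\ell_ud],\qquad (\hE_0-\E)\ell_u^2
\end{equation}
are all $\tO_P(\rho)$. Indeed, clipping changes the relevant moments by $o(1/n)$. Apply Hoeffding's inequality to the clipped moments and Bernstein's inequality to the other terms, with a union bound over an $n^{-C}$-net of $\cB^2$. The logarithm of the size of this net is $O(s\log n)$. On the event that all pilot covariates have norm at most $p$, the functions in \eqref{eq:conc} are Lipschitz with constants polynomial in $n$, which extends the bound off the net. By \eqref{eq:rates}, all four quantities are at most $\epsilon$ in absolute value w.h.p.

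\medskip\noindent$\bullet$ \emph{Step 1.} If $\Gamma(u)$ and $\Gamma(u')$ lie in the same ball of Lemma \ref{lem:entropy}, then $\sup_h|\widehat\kappa[h,u]-\widehat\kappa[h,u']|\le C\epsilon<\beps$. Hence $\log|\cU|\le Cm\log n$.

\medskip\noindent$\bullet$ \emph{Step 2.} The weights $\omega^u_i=\ell_u(x_i)$ are feasible, by \eqref{eq:conc}.

\medskip\noindent$\bullet$ \emph{Step 3.} Given the covariates, each $\hE_0[\omega^uw]$ is centered Gaussian with variance at most $\sigma^2(\log n)/n_0$. Therefore, w.h.p.,
\[
\max_{u\in\cU}|\hE_0[\omega^uw]|\le C\sqrt{m(\log n)^3/n}\le\brho\,\epsilon .
\]
Together with Lemma \ref{lem:lasso}, this shows that $\theta$ itself is feasible.

\medskip
It follows that $\|\widetilde\theta-\theta\|\le2\brho$, and that $|\hE_0[\omega^u\<\theta-\widetilde\theta,x\>]|\le2\brho\,\epsilon$ for $u\in\cU$. Let $h=(\vartheta-\widetilde\vartheta)/(2\brho)\in\cB$. The constraints of step 2 give $|\widehat\kappa[h,u]|\le\epsilon+2\beps$ for $u\in\cU$. By maximality of $\cU$ and \eqref{eq:conc}, $|\kappa[h,u]|\le5\beps$ for every $u\in\cB$. Taking $u=(\gamma-\widehat\gamma)/\brho$ proves Lemma \ref{lem:search}. \qed

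\section{Proof of Theorem \ref{thm:stat} (statistical lower bound)}\label{sec:statproof}

We first construct a two-dimensional random effect that imitates a nonzero $\beta$ as far as possible. We then hide this effect along two sparse directions of the design.

\subsection{A least favorable random effect}

Let $\varphi$ and $\varphi_2$ be the standard Gaussian densities on $\R$ and $\R^2$. Let $Q$ be the law of $(v,w)$, and let $Q_1$ be the law of $(v,w+tv/\sqrt n)$. Thus $P_*=\N(0,{\rm I})\otimes Q_1$. For small $r>0$, put $\nu_r^2=\nu^2-r^2$ and $\sigma_r^2=\sigma^2-r^2$. Let $v'=v_0+\nu_rG$ and $w'\sim\N(0,\sigma_r^2)$ be independent. If $\eta\sim\varphi_2$ is independent of them, then $r\eta+(v',w')$ has law $Q$.

\begin{lemma}\label{lem:effect}
Fix $K\ge2$ and $\iota>0$. Let $r\to0$ with $\Delta=1/(\sqrt n\,r^K)\to0$. There are centered densities $\pi$ on $\R^2$ with $|\pi/\varphi_2-1|\le C\Delta$ for which the following holds. Let $Q_0$ be the law of $r\eta+(v',w')$ with $\eta\sim\pi$. Any randomized test of asymptotic level $\alpha$ under $Q_0^n$ has power at most
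\[
\Phi\big(t\sqrt{I_K(f)}/\sigma+\iota-q_\alpha\big)+o(1)
\]
under $Q_1^n$. For $K=2$, the same conclusion holds with $Q_0$ the law of $(v'+r\eta_1,\,w+r'\eta_1)$, where $\eta\sim\varphi_2$ and $r'=O(r\Delta)$. For $K=1$, it holds with $Q_0=Q$.
\end{lemma}

\begin{proof}
Let $g=\sum_{j=1}^{K-1}c_j(-1)^jf^{(j)}/f$ attain the minimum in \eqref{eq:IK}. Take a smooth, compactly supported $\omega\ge0$ such that $\chi=\omega\varphi$ is a probability density and $\|\omega-1\|_{L^2(\varphi)}$ is small. Define
\[
\pi=\varphi_2+\frac t{\sqrt n}\sum_{j=1}^{K-1}c_j(-r)^{-j-1}\,\chi^{(j)}\otimes\chi' .
\]
Since $\chi^{(j)}$ and $\chi'$ integrate to zero, $\pi$ has mass one and mean zero. Since $\chi$ has compact support, $|\pi/\varphi_2-1|\le C\Delta$.

With $\chi_r=\chi(\cdot/r)/r$, the density of $r\eta$ is that of $\N(0,r^2{\rm I})$ plus
\[
\frac t{\sqrt n}\sum_jc_j\big((-1)^j\chi_r^{(j)}\big)\otimes(-\chi_r').
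\]
Convolve with the law of $(v',w')$, and move the derivatives onto its Gaussian factors. This gives $dQ_0/dQ=1+t\ell_0/\sqrt n$, where
\[
\ell_0=\E\big[\omega(\eta_1)\omega(\eta_2)S\mid d,y\big],\qquad
S=\frac{w'}{\sigma_r^2}\sum_jc_j\nu_r^{-j}{\rm He}_j(G).
\]
Here ${\rm He}_j$ is the $j$-th Hermite polynomial, and the expectation refers to $(d,y)=r\eta+(v',w')$ with $\eta\sim\varphi_2$. The same computation with $\omega\equiv1$ gives $\E[S\mid d,y]=g(d)y/\sigma^2$. The variable $S$ is independent of $\eta$ and has bounded moments. Hence $\ell_0$ is bounded in $L^4(Q)$, and
\[
\|\ell_0-g(d)y/\sigma^2\|_{L^2(Q)}\le C\|\omega-1\|_{L^2(\varphi)}.
\]

For the second construction, take $r'=c_1t/(\sqrt n\,r)$. Expanding the Gaussian likelihood ratio gives
\[
dQ_0/dQ=1+r'\,\E[\eta_1\mid d]\,y/\sigma^2+O_{L^4}(r'^2).
\]
We have $\E[\eta_1\mid d]=-rf'(d)/f(d)$ and $\sqrt n\,r'^2=O(\Delta)$. So in this case $\ell_0\to g(d)y/\sigma^2$ in $L^4(Q)$. For $K=1$, both $\ell_0$ and $g$ are zero.

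Similarly, $dQ_1/dQ=1+t\ell_1/\sqrt n$, where $\ell_1$ converges in $L^4(Q)$ to the product $d\cdot y/\sigma^2$. With $\omega$ chosen suitably, we have in all cases
\[
\limsup_n\;t\,\|\ell_1-\ell_0\|_{L^2(Q)}\le t\sqrt{I_K(f)}/\sigma+\iota .
\]
The $\ell_j$ are centered and have bounded fourth moments. Thus, under $Q^n$,
\[
\log\frac{dQ_j^n}{dQ^n}=\frac t{\sqrt n}\sum_{i=1}^n\ell_j(d_i,y_i)-\frac{t^2}2\|\ell_j\|_{L^2(Q)}^2+o_P(1).
\]
Pass to a subsequence along which the covariance of $(\ell_0,\ell_1)$ converges, and let $D$ be the limit of $t\|\ell_1-\ell_0\|_{L^2(Q)}$. By the central limit theorem and Le Cam's third lemma, $\log(dQ_1^n/dQ_0^n)$ is asymptotically $\N(-D^2/2,D^2)$ under $Q_0^n$. The Neyman--Pearson lemma bounds the limiting power by $\Phi(D-q_\alpha)$.
\end{proof}

\subsection{Hiding the effect}

Let $\mu$ be a law of $(\zeta,d,y)\in\R^2\times\R^2$ whose $(d,y)$-marginal is $Q_0$. For orthonormal $u=(u_1,u_2)$, define $P_{\mu,u}$ as follows. The vector $(\<u_1,z\>,\<u_2,z\>,d,y)$ has law $\mu$, and the component of $z$ orthogonal to $u_1,u_2$ is an independent standard Gaussian. Let $P_0=\N(0,{\rm I})\otimes Q_0$.

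Choose two disjoint blocks of $p'=\lfloor(p-1)/2\rfloor$ coordinates. Let $u_l=\mathbf 1_{S_l}/\sqrt s$, where $S_1,S_2$ are independent uniform $s$-subsets of the two blocks. The next lemma is a second-moment calculation of the type used in \cite{CG}.

\begin{lemma}\label{lem:hide}
If $\chi^2(\mu\,\|\,\varphi_2\otimes Q_0)\le Cs/n$, then ${\rm TV}(\E_uP_{\mu,u}^n,\,P_0^n)\to0$.
\end{lemma}
\begin{proof}
Let $\mathcal L_u=dP_{\mu,u}/dP_0$. For an independent copy $u'$, set $J_l=|S_l\cap S_l'|$. Under $P_0$, the projections of $z$ on $u$ and $u'$ have cross-covariance ${\rm diag}(J_1/s,J_2/s)$. Also $\E_{P_0}[\mathcal L_u\mid d,y]=1$. Expanding in Hermite polynomials of these projections gives
\[
1\le\E_{P_0}[\mathcal L_u\mathcal L_{u'}]\le1+\frac{J_1+J_2}{s}\cdot\frac{Cs}n .
\]
Comparing the hypergeometric law with the binomial law, we obtain
\[
1+\chi^2(\E_uP_{\mu,u}^n\,\|\,P_0^n)\le\E e^{C(J_1+J_2)}\le\big(1+e^Cs/p'\big)^{2s}.
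\]
This tends to one because $s^2/p\to0$.
\end{proof}

If $k=1$, then $\N(0,{\rm I})\otimes Q$ is a null model, and Lemma \ref{lem:effect} proves the theorem. Otherwise apply that lemma with $K=k_*$ and $r=\rho$, using the first construction for $k\ge3$ and the second for $k=2$. Let $\mu$ be the law of $(\eta,d,y)$. By \eqref{eq:rates}, in both cases
\[
\delta_0=\sup|\pi/\varphi_2-1|=O(\rho),\qquad (d,y)=B\eta+\nu_1G_1+\text{(independent term)}.
\]
Here $\pi=\varphi_2$ in the second construction, $\|B\|\le C\rho$, $G_1\sim\varphi_2$, and $\nu_1=\min(\nu,\sigma)/2$.

By data processing, it suffices to verify the hypothesis of Lemma \ref{lem:hide} for the law $\mu'$ of $(\eta,W)$, where $W=B\eta+\nu_1G_1$. Let $p_\eta$ be the conditional density of $W$, and let $\bar p$ be its marginal density. Since $1/2\le\pi/\varphi_2\le3/2$,
\[
\chi^2(\mu'\,\|\,\varphi_2\otimes\bar p)\le2\delta_0^2+3\int\frac{\Var_\pi(p_\eta)}{\E_\pi p_\eta}
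\le2\delta_0^2+9\int\frac{\Var_{\varphi_2}(p_\eta)}{\E_{\varphi_2}p_\eta}.
\]
The last integral equals $\det({\rm I}+B^{\sf T}B/\nu_1^2)-1=O(\rho^2)$, so the hypothesis holds.

Each $P_{\mu,u}$ is a model \eqref{eq:model} with $\beta=0$, $\gamma=ru_1$ and $\vartheta=ru_2$, or $\vartheta=r'u_1$ when $k=2$. Its innovation $v'$ is independent of $z$. The vector $z$ is centered, with density between $1/2$ and $3/2$ times the standard Gaussian density. Hence $P_{\mu,u}\in\cP_n(L')$ for a fixed $L'$.

A valid test therefore has asymptotic level $\alpha$ under the mixture, and so under $P_0^n$. Under both $P_0$ and $P_*$, the vector $z$ is standard Gaussian and independent of $(d,y)$, so it only randomizes the test. Apply Lemma \ref{lem:effect} and let $\iota\downarrow0$. \qed

\section{Proof of Theorem \ref{thm:comp} (computational lower bound)}\label{sec:pcproof}

For $k\le2$ the claim is Theorem \ref{thm:stat}, so let $k\ge3$. The random effect of order $k$ requires a perturbation of the design that is statistically detectable. We show that detecting it would solve planted clique.

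Choose $\varsigma>0$ small, and put $\delta=n^{-\varsigma}$ and $r=\delta^2\rho$. By \eqref{eq:rates} we may arrange that $\sqrt n\,r^k\to\infty$ and $(2+\varsigma)a<b$. Let $\pi$ and $Q_0$ be given by the first construction of Lemma \ref{lem:effect} with $K=k$.

\subsection{The null models}

Let $\eta\sim\pi$ and $G_0,G_1\sim\varphi_2$ be independent. With $\nu_1$ as above, define
\[
A=\sqrt{1+\delta^2}\,G_0,\qquad \zeta=\delta\eta+A,\qquad W=\delta\rho\,\zeta+\nu_1G_1=r\eta+V,\qquad V=\delta\rho A+\nu_1G_1 .
\]
The coordinates of $V$ have variance $\nu_2^2=\nu_1^2+\delta^2\rho^2(1+\delta^2)$. Set $(d,y)=W+(v'',w'')$, where the added pair is independent of the rest and has independent coordinates
\[
v''=v_0+\N(0,\nu_r^2-\nu_2^2),\qquad w''\sim\N(0,\sigma_r^2-\nu_2^2).
\]
Then $(d,y)\sim Q_0$. Let $\mu$ be the law of $(\zeta,d,y)$.

For $s$-sparse orthonormal $u_1,u_2$, the law $P_{\mu,u}$ is a model \eqref{eq:model} with $\beta=0$, $\gamma=\delta\rho\,u_1$ and $\vartheta=\delta\rho\,u_2$. Its vector $z$ has covariance at least ${\rm I}$. It is also a bounded linear image of a centered vector whose density is at most $3/2$ times the standard Gaussian density. So $P_{\mu,u}\in\cP_n(L')$ for a fixed $L'$.

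In each coordinate, subtract one from the variance of $A$ in the covariance matrix of $(A,V)$. The result has determinant $\delta^2\{\nu_2^2-\rho^2(1+\delta^2)^2\}>0$. We may therefore write $A=A'+G_2$, where $(A',V)$ is Gaussian and $G_2\sim\varphi_2$ is independent of $(A',V,\eta)$. With $\xi=\delta\eta+A'$,
\begin{equation}\label{eq:latent}
\zeta=\xi+G_2,\qquad G_2\text{ independent of }(\xi,W).
\end{equation}
We need three facts about this representation.
\begin{enumerate}
\item $\xi/\delta$ is uniformly sub-Gaussian.
\item The law of $\xi$ given $W$ can be sampled efficiently. Indeed, the law of $(\eta,A',V)$ is Gaussian up to a factor in $[1/2,3/2]$, so rejection sampling applies.
\item $\|\E[\xi\mid W]\|\le C\delta\rho\log n$ when $\|W\|\le\log n$. To see this, note that
\[
\E[\xi\mid W]=\E[\zeta\mid W]=\frac{\E_\zeta[\zeta(e^{X}-1)]}{\E_\zeta e^X},\qquad
X=\frac{2\delta\rho\<\zeta,W\>-\delta^2\rho^2\|\zeta\|^2}{2\nu_1^2},
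\]
where $\E_\zeta$ integrates the centered sub-Gaussian vector $\zeta$ with $W$ fixed. Now use $|e^X-1|\le|X|e^{\max(X,0)}$ and $\E_\zeta e^X\ge e^{\E_\zeta X}\ge1/2$.
\end{enumerate}

\subsection{The reduction}

Take a graph as in Conjecture \ref{conj:pc} with $q=3s$ parts. Divide the parts into three groups of $s$, and let $S_1,S_2,S_3$ be the planted vertices in each group.

\medskip\noindent$\bullet$ \emph{Gaussianizing the graph.}
Put $\tau=1/\log n$ and $\upsilon(u)=\min\{1,\frac12e^{\tau u-\tau^2/2}\}$. Replace each edge by a sample from the density proportional to $\upsilon\varphi$, and each non-edge by a sample from the density proportional to $(1-\upsilon)\varphi$. The minimum equals one only for $u>c\log n$. Hence a fair bit is mapped to $\N(0,1)$, and an edge to $\N(\tau,1)$, up to total variation errors smaller than any power of $n$.

Apply this to the pairs between group $l\in\{1,2\}$ and group 3. Up to a total error $o(1)$, we obtain two $sN\times sN$ matrices $Y_1,Y_2$. Under the null they have independent standard Gaussian entries. Under the alternative, $\tau\mathbf 1_{S_l}\mathbf 1_{S_3}^{\sf T}$ is added to $Y_l$.

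\medskip\noindent$\bullet$ \emph{Inserting the latent variables.}
Draw independent copies $W_1,\dots,W_n$ of $W$. Assign each index $i$ to one of the $s$ parts of group 3, with at most $\lceil n/s\rceil$ indices per part. For each vertex $j$ of the part assigned to $i$, draw $\xi^{ij}$ independently from the law of $\xi$ given $W=W_i$. Define $sN\times n$ matrices by
\[
(R_l)_{ji}=\frac{\xi^{ij}_l}{\tau\sqrt s}\ \text{ for these pairs }(j,i),\qquad (R_l)_{ji}=0\ \text{ otherwise.}
\]

We claim that $\|R_l\|\le1$ w.h.p. After reordering columns, $\tau\sqrt s\,R_l$ is block diagonal. It has $s$ blocks, each with $N$ rows and at most $\lceil n/s\rceil\le N$ columns. Given $W_1,\dots,W_n$, the entries of the blocks are independent.

By fact 3, the conditional mean of every block has norm $\tO_P(\delta\rho\sqrt{Nn/s})=\tO_P(\delta\sqrt N)$. For the centered blocks, symmetrize and apply the standard norm bound for matrices with independent sub-Gaussian entries, conditionally on the $\xi^{ij}$. Their largest norm has expectation at most
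\[
C\big(\sqrt N+\sqrt{\log s}\big)\,\E\max_{i,j}\|\xi^{ij}\|=\tO(\delta\sqrt N),
\]
by fact 1. Thus $\|R_l\|=\tO_P(\delta\sqrt{N/s})=\tO_P(n^{-\varsigma/2})$, which proves the claim. The reduction stops in the unlikely event that $\|R_l\|>1$.

\medskip\noindent$\bullet$ \emph{Forming the sample.}
With fresh standard Gaussian matrices $G_l'$, compute
\[
Z_l=Y_lR_l+G_l'({\rm I}-R_l^{\sf T}R_l)^{1/2},\qquad l=1,2 .
\]
Let $z_i$ consist of the $i$-th columns of $Z_1$ and $Z_2$, padded with independent standard Gaussians to dimension $p-1$. This is possible because $2sN\le p-1$ for large $n$. Finally, let $(d_i,y_i)=W_i+(v_i'',w_i'')$.

Given all the $W_i$ and $\xi^{ij}$, the noise in $Z_l$ has independent standard Gaussian entries. Under the null graph, the output therefore has law $P_0^n$, up to $o(1)$ in total variation.

Under the planted graph, let $j(i)$ be the unique planted vertex in the part assigned to $i$, and put $u_l=\mathbf 1_{S_l}/\sqrt s$. Then
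\[
z_i=\xi_1^{ij(i)}u_1+\xi_2^{ij(i)}u_2+\N(0,{\rm I}).
\]
Given the planted sets, the pairs $(\xi^{ij(i)},W_i)$ are independent copies of $(\xi,W)$. By \eqref{eq:latent}, the output is within $o(1)$ of a mixture of the laws $P_{\mu,u}^n$.

A valid polynomial-time test rejects this mixture with probability at most $\alpha+o(1)$. The reduction runs in polynomial time, so Conjecture \ref{conj:pc} gives the same bound under $P_0^n$. Apply Lemma \ref{lem:effect} with $K=k$ and let $\iota\downarrow0$. \qed

\appendix

\section{Proof of Proposition \ref{pro:I}}\label{app:I}

Let $\cG_K$ be the orthogonal complement of $\cN_K$ in $L^2(f)$, so that $I_K$ is the squared distance from $v$ to $\cG_K$. A linear functional that vanishes on the common kernel of finitely many functionals is a combination of them. Hence $g\in\cG_K$ exactly when, for some constants $c_j$,
\begin{equation}\label{eq:dual}
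\E[g(v)\psi(v)]=\sum_{j<K}c_j\E\psi^{(j)}(v)\qquad\text{for all }\psi\in\cF_\infty .
\end{equation}
Let $\cM(\zeta)=\E e^{\zeta v}$. By analytic continuation from dyadic frequencies, \eqref{eq:dual} implies
\begin{equation}\label{eq:mgf}
\E[g(v)e^{\zeta v}]=\cM(\zeta)\sum_{j<K}c_j\zeta^j\qquad\text{for all }\zeta\in\mathbb C .
\end{equation}

\emph{(a)} The function $(-1)^jf^{(j)}(v)/f(v)=\nu^{-j}\E[{\rm He}_j(G)\mid v]$ is square integrable and represents the functional $\psi\mapsto\E\psi^{(j)}(v)$. So these functions, for $0\le j<K$, span $\cG_K$. The constant function is orthogonal to the others and to $v$, and may be dropped.

\emph{(b)} We use a classical device from the theory of characteristic functions. The function $\cM$ is entire of order at most two. If it had no zero, Hadamard's theorem would make $f$ Gaussian. Let $\zeta_0$ be a zero, of multiplicity $m$. By \eqref{eq:mgf}, the function $\psi_0(v)=v^{m-1}e^{\zeta_0v}$ satisfies $\E[g\psi_0]=0$ for every $g\in\cG_K$ and every $K$. On the other hand, $\E[v\psi_0]=\cM^{(m)}(\zeta_0)\ne0$. Cauchy--Schwarz gives $I_K\ge|\cM^{(m)}(\zeta_0)|^2/\E|\psi_0|^2$.

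\emph{(c)} Let $\xi$ be a centered Bernoulli variable whose $K$-th cumulant is nonzero; any small enough success probability will do. Take $v=G+\delta\xi$ with $\delta\to0$.

Define polynomials $A_j$ by $e^{\zeta v}/\cM(\zeta)=\sum_jA_j(v)\zeta^j/j!$, as in \cite{JMS}. By \eqref{eq:mgf}, $A_{K-1}$ is orthogonal to $\cG_{K-1}$. Moreover $\E[vA_{K-1}(v)]$ is the $K$-th cumulant of $v$, and $\E A_{K-1}(v)^2\le C$. Hence $I_{K-1}\ge c\,\delta^{2K}$.

For $\psi\in\cN_K$, put $F(u)=\E\psi(G+u)$. For each $j<K$ we have $\E F^{(j)}(\delta\xi)=0$, so $F^{(j)}$ has a zero in $[-\delta,\delta]$. Therefore
\[
\sup_{|u|\le\delta}|F(u)|\le(2\delta)^K\sup_{|u|\le\delta}|F^{(K)}(u)|\le C\delta^K\|\psi\|_{L^2(f)} .
\]
The last step is Cauchy--Schwarz, with $\int\varphi^{(K)}(x-u)^2/f(x)\,dx\le C$ for $|u|\le\delta\le1$. Gaussian integration by parts and $\E\psi'(v)=0$ now give
\[
|\E[v\psi(v)]|=|\E[\delta\xi F(\delta\xi)]|\le C\delta^{K+1}\|\psi\|_{L^2(f)}.
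\]
Thus $I_K\le C\delta^{2K+2}$, and $I_{K-1}/I_K\ge c\,\delta^{-2}\to\infty$. \qed

\begin{thebibliography}{BBH18}\small
\bibitem[BB19]{BB} M. Brennan and G. Bresler, Average-case lower bounds for learning sparse mixtures, robust estimation and semirandom adversaries, arXiv:1908.06130. See also Reducibility and statistical-computational gaps from secret leakage, COLT 2020.
\bibitem[BBH18]{BBH} M. Brennan, G. Bresler and W. Huleihel, Reducibility and computational lower bounds for problems with planted sparse structure, COLT 2018.
\bibitem[BJW24]{BJW} S. Bonhomme, K. Jochmans and M. Weidner, A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models, arXiv:2412.10304.
\bibitem[BR13]{BR} Q. Berthet and P. Rigollet, Complexity theoretic lower bounds for sparse principal component detection, COLT 2013.
\bibitem[BRT09]{BRT} P. Bickel, Y. Ritov and A. Tsybakov, Simultaneous analysis of Lasso and Dantzig selector, Ann. Statist. 37 (2009).
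\bibitem[BZ22]{BZ} P. Bellec and C.-H. Zhang, De-biasing the Lasso with degrees-of-freedom adjustment, Bernoulli 28 (2022).
\bibitem[CD16]{CD} S. Chatterjee and A. Dembo, Nonlinear large deviations, Adv. Math. 299 (2016).
\bibitem[CG17]{CG} T. Cai and Z. Guo, Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity, Ann. Statist. 45 (2017).
\bibitem[Eld18]{El} R. Eldan, Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations, Geom. Funct. Anal. 28 (2018).
\bibitem[ET26]{ET} J. C. Escanciano and J. Terschuur, The statistical cost of second-order orthogonality, arXiv:2611.25702.
\bibitem[GBRD14]{vdG} S. van de Geer, P. B\"uhlmann, Y. Ritov and R. Dezeure, On asymptotically optimal confidence regions and tests for high-dimensional models, Ann. Statist. 42 (2014).
\bibitem[JM14]{JM14} A. Javanmard and A. Montanari, Confidence intervals and hypothesis testing for high-dimensional regression, J. Mach. Learn. Res. 15 (2014).
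\bibitem[JM18]{JM} A. Javanmard and A. Montanari, Debiasing the Lasso: optimal sample size for Gaussian designs, Ann. Statist. 46 (2018); arXiv:1508.02757.
\bibitem[JMS25]{JMS} J. Jin, L. Mackey and V. Syrgkanis, It's hard to be normal: the impact of noise on structure-agnostic estimation, NeurIPS 2025; arXiv:2507.02275.
\bibitem[Lu26]{Lu} J. Lu, Optimal linear functional estimation for proportionally high-dimensional linear models, arXiv:2610.06875.
\bibitem[MSZ18]{MSZ} L. Mackey, V. Syrgkanis and I. Zadik, Orthogonal machine learning: power and limitations, ICML 2018.
\bibitem[MW15]{MW} Z. Ma and Y. Wu, Computational barriers in minimax submatrix detection, Ann. Statist. 43 (2015).
\bibitem[RSZZ15]{RSZZ} Z. Ren, T. Sun, C.-H. Zhang and H. Zhou, Asymptotic normality and optimalities in estimation of large Gaussian graphical models, Ann. Statist. 43 (2015).
\bibitem[RZ13]{RZ} M. Rudelson and S. Zhou, Reconstruction from anisotropic random measurements, IEEE Trans. Inform. Theory 59 (2013).
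\bibitem[THZ26]{THZ} R. Tang, Y. Han and A. Zhang, Statistical and computational limits for cumulant tensor inference, arXiv:2603.26029.
\bibitem[WL96]{WL} R. Waterman and B. Lindsay, Projected score methods for approximating conditional scores, Biometrika 83 (1996).
\bibitem[XH26]{XH} J. Xie and D. Huang, Linear functional testing with general loadings in sparse regression: separation rates and computational barriers, arXiv:2605.21360.
\bibitem[ZZ14]{ZZ} C.-H. Zhang and S. Zhang, Confidence intervals for low dimensional parameters in high dimensional linear models, J. R. Stat. Soc. B 76 (2014).
\end{thebibliography}

\end{document}
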